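\documentclass[oneside]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hU}{\widehat{U}}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title{Finite Symmetries of $\CP^2$ and $\CP^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

A finite group of homeomorphisms of a sphere or a projective space need not be
conjugate to a group of isometries. One may still ask whether it is
\emph{isomorphic} to such a group. The answer can depend on whether the action
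is locally linear, that is, modelled near each point on a representation of the
isotropy group. For example, a finite group with an orientation preserving,
locally linear action on $S^4$ embeds in $SO(5)$, and this is false for
topological actions (cf. [5]). In other situations local linearity can be
dropped. McCooey [14] proved that a finite group acting locally linearly and
homologically trivially on a closed $4$-manifold with $H_1=0$ and $b_2\geq 3$ is
abelian of rank at most two, and Ye [19] extended this to topological actions.

Consider the complex projective spaces. Let $\hU(k)$ be the group of unitary and
antiunitary maps of $\C^k$, and put $\Gamma_k=\hU(k)/S^1=PU(k)\rtimes\Z_2$. Then
$\Gamma_{n+1}$ is the isometry group of $\CP^n$. By Ker\'ekj\'art\'o's theorem
(cf. [12]) every finite group of homeomorphisms of $\CP^1$ is conjugate into
$\Gamma_2=O(3)$. Hambleton and Lee [10] and Wilczy\'nski [17] showed that a
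finite group acting locally linearly and homologically trivially on $\CP^2$
embeds in $PU(3)$. Wilczy\'nski [18] later removed the homological assumption,
with $\Gamma_3$ in place of $PU(3)$. All three papers assume local linearity.

For $n\geq3$ there are descriptions of the fixed sets of particular groups
(cf. [2], [16]) and theorems on abelian subgroups of bounded index (cf. [15]). As
far as we know, however, the finite groups acting on $\CP^3$ have not been
determined, even for smooth actions. Thus the following question is open for
topological actions when $n=2$, and in every category when $n=3$.

\medskip
\noindent\textbf{Problem}: \emph{Is every finite group of homeomorphisms of
$\CP^n$ isomorphic to a subgroup of $\Gamma_{n+1}$?}
\medskip

We settle both cases.

\begin{theorem}
Let $n=2$ or $3$, and let $M$ be a closed topological $2n$-manifold with the
integral cohomology ring of $\CP^n$. Let $G$ be a finite group acting effectively
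on $M$ by homeomorphisms. Then there is an injective homomorphism
$G\to\Gamma_{n+1}$ which maps an element into $PU(n+1)$ if and only if that
element acts trivially on $H^2(M;\Z)$.
\end{theorem}

In particular a finite group of orientation preserving diffeomorphisms of
$\CP^3$, or of symplectomorphisms for any symplectic form, embeds in $PU(4)$. The
nonabelian finite simple groups acting on $\CP^3$ are $A_5$, $A_6$, $A_7$,
$PSL_2(7)$ and $PSU_4(2)$.

The proof has to get around two obstacles. First, a topological action has no
tangent representations and no normal bundles, and its fixed sets may be wild. We
work instead with the line bundle whose Chern class generates $H^2(M;\Z)$. The
price is that a fixed $2$-sphere is not known to have degree $\pm1$, and we must
control the parity of this degree. Second, for $n=3$ an element of prime order
$p$ may fix a $4$-dimensional set which resembles $\CP^2$ only modulo $p$. Its
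centralizer involves other primes, so the case $n=3$ does not follow from the
case $n=2$ by induction.

Our description of fixed sets by weights is a form of the theorem of Su and
Bredon ([16], [2, Ch.~VII]). Combining fixed point theory with a classification
of simple groups is the method of [10] and [17]. Ruling out topological actions
by means of a short list of small subgroups is a technique which Kwasik and Sun
[13] used for $\R^3$.

\section{Proofs}

In this section $M$ and $G$ are as in Theorem 1, $m=n+1$, and $x$ generates
$H^2(M;\Z)$. Define $\eps:G\to\{\pm1\}$ by $g^*x=\eps(g)x$, and let
$G_0=\ker\eps$. A homomorphism from $G$ to $\hU(k)$ or $\Gamma_k$ is
\emph{compatible} if the image of $g$ is unitary exactly when $\eps(g)=1$. We
call $G$ \emph{standard} if it has a compatible embedding in $\Gamma_m$.
Cohomology means \v{C}ech cohomology. Ker\'ekj\'art\'o's theorem will be used
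without comment.

\subsection{Outline of Proof}

A circle extension $\wt G$ of $G$ acts on the line bundle $L$ with $c_1(L)=x$. An
abelian $p$-subgroup of $G_0$ with abelian preimage in $\wt G$ has $m$ weights,
counted with multiplicity, just as in a linear action. There are two cases.

\underline{Case 1}: $G_0$ contains a nontrivial abelian normal subgroup of $G$.
Such a subgroup can be chosen of one of three kinds.

\textbf{A.} All its weights have multiplicity at most $2$. Its fixed set then
consists of points and spheres, and from these we assemble an $m$-dimensional
representation of $\wt G$.

\textbf{B.} Its preimage in $\wt G$ is a Heisenberg group. We use the uniqueness
of the Heisenberg representation.

\textbf{C.} We have $n=3$ and the multiplicities are $(3,1)$. If no subgroup of
kind A exists, we show that $G$ embeds in $\hU(3)$.

\underline{Case 2}: There is no such subgroup. The weights then exclude all but
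five simple groups from the socle, and they determine which outer automorphisms
can occur.

\subsection{Preliminaries}

We start with a familiar lifting argument (cf. [11]).

\begin{lemma}
Let a finite group $H$ act effectively on a compact connected manifold $X$ with
$H^1(X;\Z)=0$. Let $L$ be a Hermitian line bundle on $X$ and $\eps:H\to\{\pm1\}$ a
homomorphism with $h^*c_1(L)=\eps(h)c_1(L)$. Let $\mathcal A$ be the group of
fibrewise isometries of $L$ which cover some $h\in H$ and are linear or antilinear
according to $\eps(h)$. Then $\mathcal A$ has a subgroup which maps onto $H$ with
kernel the constant scalars $S^1$. Any two such subgroups are conjugate.
\end{lemma}

\begin{proof}
The group $\mathcal A/S^1$ is an extension of $H$ by
$C(X,S^1)/S^1=C(X,\R)/\R$. This is a real vector space, so its first and second
cohomology groups over $H$ vanish.
\end{proof}

Fix $L\to M$ with $c_1(L)=x$ and such an extension
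$1\to S^1\to\wt G\to G\to1$. The preimage of $H\leq G$ is denoted by $\wt H$. If
$g,h\in G_0$ commute, the commutator of their lifts is a scalar
$\langle g,h\rangle$. This pairing is bimultiplicative, and conjugating both
entries by $k\in G$ raises it to the power $\eps(k)$. An abelian subgroup of $G_0$
is \emph{untwisted} if the pairing vanishes on it.

If $H\leq G_0$ fixes a point $y$, then $\wt H$ acts on $L_y$ by a character, the
\emph{weight} of $H$ at $y$. Hence $\wt H\cong H\times S^1$, and abelian subgroups
of $H$ are untwisted. The weight is locally constant on $M^H$, and the ratio of
two weights is a character of $H$.

\begin{lemma}
Let $A\leq G_0$ be an untwisted abelian $p$-group. For a weight $\chi$ of $A$ let
$X_\chi\subset M^A$ be the set where it is attained.
\begin{enumerate}
\item[(a)] $H^*(X_\chi;\F_p)=\F_p[x]/(x^{m_\chi})$, where the \emph{multiplicities}
$m_\chi\geq1$ have sum $m$. In particular the $X_\chi$ are the components of $M^A$.
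\item[(b)] If $m_\chi=1$, then $X_\chi$ is a point. If $m_\chi=2$, then $X_\chi$ is
a $2$-sphere on which $L$ has degree prime to $p$.
\item[(c)] The ratios of the weights generate $\Hom(A,S^1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The unit circle bundle $\mathcal S$ of $L$ is a homology $(2m-1)$-sphere. Its
part $\mathcal S_\chi$ over $X_\chi$ is the fixed set of the finite $p$-group
$\ker\chi$, so it is a mod $p$ cohomology sphere. By the Gysin sequence its
dimension is odd, say $2m_\chi-1$, and $X_\chi$ has the stated cohomology.

Let $B<A$ have index $p$, let $a\in A-B$, and let $\beta$ be a weight of $B$.
Choose a lift of $a$ whose $p$-th power is trivial on $\mathcal S_\beta$. Together
with the $p$-th roots of unity, which act freely, it gives an action of $\Z_p^2$
on $\mathcal S_\beta$. The nonempty fixed sets of the subgroups of order $p$ are
the $\mathcal S_\chi$ with $\chi$ extending $\beta$. Borel's formula
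[1, Ch.~XIII] gives $m_\beta=\sum m_\chi$ over these $\chi$. By induction
$\sum m_\chi=m$, and every weight of a subgroup of $A$ extends to a weight of $A$.

(b) Components of $M^A$ are orientable $\F_p$-cohomology manifolds [1, Ch.~V], so
$X_\chi$ has dimension $2m_\chi-2$. Metrizable cohomology manifolds of dimension at
most $2$ are manifolds [3, V.16]. Now apply (a).

(c) If all ratios are trivial on $a\in A$, then $\langle a\rangle$ has a single
weight, of multiplicity $m$. Its fixed set then has nonzero cohomology in degree
$2n$, so it is $M$. Thus $a=1$.
\end{proof}

We call a nontrivial untwisted abelian $p$-subgroup \emph{thin} if all its
multiplicities are at most $2$. Otherwise $n=3$ and the multiplicities are $(3,1)$,
and we call the subgroup \emph{scalar}. We say that the action is \emph{pointed}
if $n=3$ and $G$ has a fixed point.

For an abelian $B\leq G_0$, let $W(B)$ be the group of automorphisms
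$b\mapsto(gbg^{-1})^{\eps(g)}$, where $g\in N_G(B)$.

\begin{lemma}
Let $B\leq G_0$ be an abelian $p$-group.
\begin{enumerate}
\item[(a)] If $B$ is untwisted, then $W(B)$ embeds in $S_m$, and it embeds in $S_3$
if the action is pointed. If $B$ is scalar, then $B$ is cyclic and $W(B)=1$.
\item[(b)] If $p\nmid m$, then $B$ is untwisted.
\item[(c)] If $B$ is elementary abelian, its rank is at most $n$, unless $n=3$,
$B\cong\Z_2^4$ and the pairing on $B$ is nondegenerate.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) The group $N_G(B)$ permutes the components of $M^B$ and preserves
multiplicities. By Lemma 2(c), an element which preserves each component has
trivial image in $W(B)$. So $W(B)$ is a quotient of a subgroup of $S_m$. In the
pointed case one component is preserved, and $S_m$ can be replaced by $S_3$. Every
quotient of a subgroup of $S_3$ or $S_4$ embeds in that group. For scalar $B$ both
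components are preserved, and the ratio of the two weights is faithful.

(b) If $\langle a,b\rangle\neq1$, then $b$ multiplies all weights of
$\langle a\rangle$ by a nontrivial character of $p$-power order. Hence $p\mid m$.

(c) Let $R$ be the radical of the pairing, let $|B/R|=p^{2k}$, and let $I$ be a
maximal isotropic subgroup. The group $B/I$, of order $p^k$, permutes the weights
of $I$ freely. It preserves their multiplicities and their restrictions to $\wt R$.
So $p^k\mid m$, and $R$ has rank at most $m/p^k-1$ by Lemma 2(c). The claim follows.
\end{proof}

The next lemma will show that the representations we construct are faithful.

\begin{lemma}
Let $A$ be thin, and let $Y\subset M^A$ contain every isolated point of $M^A$ and at
least two points of every sphere. Let $k\in G_0$ have prime order, centralize $A$,
and fix $Y$ pointwise. Then the weight of $k$ is not constant on $Y$.
\end{lemma}

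\begin{proof}
Since $k$ and $A$ have a common fixed point, their lifts commute. So $A$ preserves
each component of $M^k$. Suppose that one component $F$ contains $Y$. Note that $Y$
has at least three points and meets at least two components of $M^A$.

If $F$ is a sphere, then $A$ preserves its orientation and fixes three points. Hence
$F\subset M^A$, which is impossible because $F$ is connected. Otherwise $F$ has
multiplicity $3$, and the other component of $M^k$ is a point $z$. Then
$z\in M^A-Y$, so $z$ lies on a sphere $X\subset M^A$. Now $k$ preserves $X$ and its
orientation and fixes three points of $X$. So $X\subset M^k$, although $z$ is
isolated in $M^k$.
\end{proof}

\subsection{Excluded Subgroups}

\begin{lemma}
The group $G_0$ contains none of the following.
\begin{description}
\item[Type 1.] A nonabelian $p$-group with $p\geq5$.
\item[Type 2.] An elementary abelian $p$-group, $p\nmid m$, on which its normalizer
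in $G_0$ induces a group that does not embed in $S_4$.
\item[Type 3.] A group $\Z_2^3$ or $\Z_2^4$ on which an element of $G_0$ induces an
automorphism of order $7$ or $15$ respectively.
\item[Type 4.] $PSL_3(3)$, $PSU_3(3)$ or $PSU_3(4)$.
\end{description}
\end{lemma}

\begin{proof}
Type 2 is excluded by Lemma 3(a),(b). For the same reason a $p$-group with $p\geq5$
centralizes its maximal abelian normal subgroups, so it is abelian. In Type 3 the
automorphism is irreducible, so the pairing is trivial or nondegenerate. The first
possibility contradicts Lemma 3(a). The second gives an element of order $15$ in
$Sp_4(2)\cong S_6$, which does not exist.

The group $PSL_3(3)$ contains $\Z_3^2\rtimes GL_2(3)$. If this $\Z_3^2$ is untwisted,
we contradict Lemma 3(a). If not, $GL_2(3)$ preserves a nonzero alternating form,
which is false.

Let $P$ be a Sylow subgroup of $PSU_3(q)$ in the defining characteristic, where $q=3$
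or $4$. Then $Z=Z(P)=P'$ is elementary abelian of order $q$, and $N(P)$ acts
irreducibly on $P/Z$, which has order $q^2$. The pairing gives a homomorphism
$P/Z\to\Hom(Z,S^1)$ with $N(P)$-invariant kernel, so it is trivial. Thus $Z$ is
untwisted and $P$ preserves each component of $M^Z$. Since $\wt Z=(\wt P)'S^1$, the
weight of $Z$ is the same at all fixed points of $P$. So at most one component of
$M^Z$ contains such a point.

If $q=4$, then $Z$ has at least three weights. Hence $M^Z$ has two isolated points, a
contradiction. If $q=3$, then $P$ has odd order, so it has a fixed point on every
component which is a point or a sphere. Hence $Z$ is scalar. But an element of $N(P)$
inverts $Z$, contrary to Lemma 3(a).
\end{proof}

For the rest of this subsection, $E\leq G_0$ is a quasisimple normal subgroup of $G$
and $S=E/Z(E)$. We assume that either $Z(E)=1$, or the action is pointed and $Z(E)$ is
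a scalar $3$-group. For $p\neq3$ the $p$-subgroups of $S$ lift isomorphically to $E$,
together with the automorphisms induced by their normalizers.

We use the classification of finite simple groups. Ranks and Schur multipliers are
taken from [9, Tables 3.3.1, 6.1.2, 6.1.3]. Subgroups and characters of individual
groups are taken from [6].

\begin{proposition}
$S$ is one of $A_5$, $A_6$, $A_7$, $PSL_2(7)$, $PSU_4(2)$.
\end{proposition}

\begin{proof}
\emph{Alternating groups.} For $k\geq8$, the group $A_k$ contains
$\Z_2^3\rtimes\Z_7$, which is of Type 3.

\emph{Sporadic groups.} The twenty-one groups of order divisible by $11$ contain a
Frobenius group $11{:}5$. The groups $J_2$, $J_3$, $He$, $Ru$, $Th$ contain Frobenius
groups $7{:}6$, $19{:}9$, $17{:}8$, $29{:}14$, $31{:}15$ respectively. All of these
give Type 2.

\emph{Lie type in characteristic $p\geq5$.} The Sylow $p$-subgroups are abelian only
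for $PSL_2(q)$. There the normalizer induces a cyclic group of order $(q-1)/2$, so
$q=5$ or $7$.

\emph{Lie type in characteristic $3$.} The Schur multiplier has order divisible by $3$
only for $PSL_2(9)=A_6$, $PSU_4(3)$, $\Omega_7(3)$ and $G_2(3)$. The last three contain
$PSU_3(3)$. This group has trivial multiplier, so it would lift to $E$. We may
therefore assume $E=S$. By Lemma 3(c) the $3$-rank is at most $n$. Apart from
${}^2G_2(3)'=PSL_2(8)$, which is treated below, this leaves
\[
PSL_2(9),\quad PSp_4(3)=PSU_4(2),\quad PSL_3(3),\quad PSU_3(3),\quad PSL_2(27).
\]
The third and fourth are of Type 4. The last has $3$-rank $3$, so $n=3$, and its
subgroup $\Z_3^3\rtimes\Z_{13}$ gives Type 2.

\emph{Lie type in characteristic $2$.} The $2$-rank is at most $4$ by Lemma 3(c). The
groups with this property are the following.
\begin{itemize}
\item $PSL_2(4)=A_5$, $PSL_3(2)=PSL_2(7)$, $Sp_4(2)'=A_6$ and $PSU_4(2)$ are on our list.
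\item $PSL_2(8)$, $PSL_2(16)$, $PSU_3(8)$, $PSU_3(16)$, $Sz(8)$ and $PSL_4(2)$ have
subgroups of Type 3.
\item $G_2(2)'=PSU_3(3)$ and $PSU_3(4)$ have trivial multiplier and are of Type 4.
\item $PSU_5(2)$ contains $11{:}5$.
\item $PSL_3(4)$ has $2$-rank $4$. By Lemma 3(c), $n=3$ and the action is not pointed,
so $E=S$. Then the subgroup $\Z_3^2\rtimes Q_8$ gives Type 2. \qedhere
\end{itemize}
\end{proof}

Let $\pi:G\to\Aut(S)\times\{\pm1\}$ be given by conjugation and $\eps$. The second
coordinate defines compatibility for homomorphisms on $\pi(G)$.

\begin{proposition}
\begin{enumerate}
\item[(a)] If $n=3$ and $Z(E)=1$, then $\pi(G)$ has a compatible embedding in $\Gamma_4$.
\item[(b)] If $n=2$ or the action is pointed, then $\pi(G)$ has a compatible embedding in
$\Gamma_3$, and $\pi(G_0)=S$. In the pointed case $E$ is $A_5$, $PSL_2(7)$ or $3.A_6$.
\end{enumerate}
\end{proposition}

\begin{proof}
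Let $\Omega$ be the image of $G$ in $\Out(S)\times\{\pm1\}$. We say that $\Omega$ is
\emph{diagonal} if it is contained in a group generated by $(\alpha,-1)$, where $\alpha$
is an outer involution. Suppose that $S$ has an irreducible projective representation of
degree $k$ whose complex conjugate is its twist by $\alpha$. Then $\alpha$ is induced by an
antiunitary map, so the corresponding extension $S.2$ embeds compatibly in $\Gamma_k$.

Let $S=PSL_2(7)$ or $A_7$, and let $B$ be a Sylow $7$-subgroup of $E$. Inner automorphisms
normalizing $B$ induce the squares in $\F_7^*$, and outer ones induce the nonsquares. Also
$-1$ is a nonsquare. Since $W(B)$ cannot be cyclic of order $6$, $\Omega$ is diagonal. The
outer automorphism interchanges two complex conjugate representations of degree $3$ of
$PSL_2(7)$, and likewise of degree $4$ of $SL_2(7)$ and of $2.A_7$. This proves (a) for both
groups and (b) for $PSL_2(7)$.

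(a) If $S=A_5$, use the real representation of degree $4$ of $S_5$ together with complex
conjugation. This embeds all of $S_5\times\{\pm1\}$.

Let $S=A_6$ and let $B=\Z_3^2$ be a Sylow subgroup. Its normalizer in $S$ induces a group
$\Z_4$ containing $-1$. Its normalizers in $PGL_2(9)$ and $M_{10}$ induce $\Z_8$ and $Q_8$,
which do not embed in $S_4$. So $\pi(G)\leq S_6\times\{\pm1\}$. The spin representation
embeds $S_6$ in $PU(4)$, and it is irreducible and quaternionic on $2.A_6$. So the
centralizer of $A_6$ in $\Gamma_4$ has order $2$ and is generated by an antiunitary element.
This element must commute with $S_6$, which gives the embedding.

Let $S=PSU_4(2)$. It has a subgroup $B=\Z_3^3$ on which the normalizers in $S$ and in
$\Aut(S)$ induce $S_4$ and $S_4\times\Z_2$. If $\Omega$ contained $(1,-1)$ or $(\alpha,1)$,
then $W(B)$ would have order at least $48$. So $\Omega$ is diagonal. The outer automorphism
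interchanges the two complex conjugate representations of degree $4$ of $Sp_4(3)$.

(b) Here $W(B)$ embeds in $S_3$ for every untwisted $p$-group $B$. Taking $B=\Z_5$ excludes
$A_7$ and $PSU_4(2)$, which contain $5{:}4$. It also shows that the image of $G$ in $\Aut(S)$
does not contain $S_5$ if $S=A_5$, and contains neither $S_6$ nor $M_{10}$ if $S=A_6$. For
$S=A_5$ we conclude that $\pi(G)\leq A_5\times\{\pm1\}\leq\Gamma_3$.

Let $S=A_6$, with Sylow subgroup $B=\Z_3^2$. The normalizer of $B$ in $S$ induces $\Z_4$, so
$B$ cannot be an untwisted subgroup of $G_0$. If $n=2$, the pairing on $B$ is therefore
nondegenerate. In the pointed case $E=3.A_6$, and commutators in $E$ give a nondegenerate
pairing on $B$ with values in the scalar group $Z(E)$. In both cases an element $g$
normalizing $B$ raises the pairing to the power $\eps(g)$, so it acts on $B$ with determinant
$\eps(g)$. Inner automorphisms have determinant $1$, and the other elements of $PGL_2(9)$ have
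determinant $-1$. Thus $\Omega$ is diagonal, with $\alpha$ the class of $PGL_2(9)$.

Finally, $\Out(A_6)$ permutes the four representations of degree $3$ of $3.A_6$ transitively.
Hence some $A_6.2$ lies in $\Gamma_3$ with antiunitary outer elements. Applying the preceding
argument to its action on $\CP^2$ shows that this group is $PGL_2(9)$.
\end{proof}

\subsection{The Case of an Abelian Normal Subgroup}

\subsubsection{Thin Subgroups}

\begin{proposition}
If $G$ has a thin normal subgroup $A$, then $G$ is standard.
\end{proposition}

\begin{proof}
The group $G$ permutes the components of $M^A$. Let $G_X$ be the stabilizer of a component $X$.

\underline{Step 1}: \emph{the action over a sphere.} Let $X$ be a sphere, and let $d>0$ be the
absolute value of the degree of $L|_X$. An element of $G_X$ preserves the orientation of $X$
exactly when it lies in $G_0$. Identify $X$ with $\CP^1$ so that $G_X$ acts through $\Gamma_2$
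and $L|_X$ is the $d$-th power of the tautological bundle. The group $\hU(2)/\mu_d$ acts
faithfully on this bundle, where $\mu_d$ denotes the $d$-th roots of unity. An element of
$\wt G_X$ which is trivial on $X$ acts on $L|_X$ by a constant. By the uniqueness in Lemma 1 we
may therefore arrange that $\wt G_X$ acts on $L|_X$ through a homomorphism
\[
\tau:\wt G_X\longrightarrow\hU(2)/\mu_d .
\]
It sends the scalar $\lambda^d$ to the class of $\lambda I$.

Call $X$ \emph{axial} if $G_X$ leaves some pair of points of $X$ invariant. If $X$ is not axial,
the image of $G_X\cap G_0$ in $SO(3)$ contains $A_4$.

\underline{Step 2}: \emph{if $X$ is not axial, then $d$ is odd.} Suppose that $d$ is even. Let
$H_1>H_2$ be the preimages in $G_X\cap G_0$ of $A_4$ and of its normal four-group. Let $P_1$ be a
Sylow $2$-subgroup of $H_2$. The Frattini argument gives a $3$-element $h\in H_1-H_2$ which
normalizes $P_1$. Put $P=[P_1,h]$. Then $P=[P,h]$, and $P$ acts on $X$ as the four-group.

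The group $H=P\langle h\rangle$ is generated by $3$-elements, and $M^A$ has at most two components
besides $X$. So $H$ preserves every component, and by Lemma 2(c) it centralizes $\wt A$. The
character $\det^{d/2}\circ\,\tau$ of $\wt H$ is the identity on $S^1$. Identify $H$ with its kernel.
Weights of subgroups of $H$ now become characters of those subgroups, and an element of $H$ which
is trivial on $X$ is trivial on $L|_X$.

On any other sphere of $M^A$, the group $P$ acts through a $2$-subgroup $\bar P<SO(3)$ with
$[\bar P,h]=\bar P$. Such a group is trivial or a four-group, and a four-group has no fixed point.
If $P$ acts trivially on a component, its weight there is $h$-invariant, hence trivial. Therefore
\begin{equation}\label{triv}
\text{the weight of $P$ is trivial at every point of $M^A\cap M^P$.}
\end{equation}

Suppose that $P'$ contains an involution $k$. Then $k$ fixes $M^A$ pointwise, and it has weight $1$
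on $X$ and at the isolated points. By Lemma 4 there is a second sphere on which it has weight $-1$.
So $k$ has multiplicities $(2,2)$, and $X$ is a component of $M^k$. By Lemma 2(b), $d$ is odd, a
contradiction.

Thus $P$ is abelian and untwisted. By Lemma 2(c) it has a nontrivial weight. Since $P=[P,h]$, the
$h$-orbit of this weight has at least three elements. As $m\leq4$, the weight has multiplicity $1$,
so it is attained at a single point. That point is fixed by $A$, because $\wt A$ centralizes $\wt P$.
This contradicts \eqref{triv}.

\underline{Step 3}: \emph{the representation.} For one component $X$ in each $G$-orbit we define a
Hermitian space $W_X$, whose dimension is the multiplicity of $X$. The group $\wt G_X$ will act on it
by unitary or antiunitary maps according to $\eps$, with $S^1$ acting by scalar multiplication. We
also define a $G_X$-invariant subset $Y_X\subset X$.
\begin{itemize}
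\item If $X$ is a point, let $W_X=L_X$ and $Y_X=X$.
\item If $X$ is axial with invariant pair $\{u,v\}$, let $W_X=L_u\oplus L_v$ and $Y_X=\{u,v\}$.
\item Otherwise $d$ is odd, and $u\mapsto\det(u)^{(d-1)/2}u$ on $U(2)$ induces an isomorphism
$\hU(2)/\mu_d\cong\hU(2)$. Let $W_X=\C^2$, with the action given by $\tau$, and let $Y_X=X$.
\end{itemize}
In each case an element acts on $W_X$ as a scalar exactly when it acts on $L|_{Y_X}$ as that scalar.
Induce each $W_X$ to $\wt G$ as a real representation, with complex structure given by $S^1$, and take
the sum. The result has complex dimension $m$, so we obtain a compatible homomorphism $G\to\Gamma_m$.

Its kernel $K\leq G_0$ meets $A$ trivially by Lemma 2(c). So $K$ centralizes $A$. Each element of $K$
fixes the union of the translates of the sets $Y_X$ pointwise, with constant weight. By Lemma 4, $K=1$.
\end{proof}

\subsubsection{Twisted Subgroups}

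Let $N\leq G_0$ be a nontrivial elementary abelian group on which the pairing is nondegenerate. Then $N$
has no fixed point. By the proof of Lemma 3(c), $|N|=r^2$ with $r\mid m$. Let $D(N)\leq G_0$ consist of
the elements whose lifts centralize $\wt N$. If $B\leq D(N)$ is an untwisted $p$-group, then $N$ preserves
every component of $M^B$. Consequently
\begin{equation}\label{noiso}
M^B\text{ has no isolated points.}
\end{equation}
So if $B\neq1$, then $n=3$ and $B$ has multiplicities $(2,2)$. In particular $B$ is thin and cyclic.

\begin{lemma}
If $r=m$, then $D(N)=1$. If $r=2$, then $D(N)$ embeds in $SO(3)$. If in addition $D(N)\cong A_5$, then
$N_G(N)$ induces only inner automorphisms on $D(N)$.
\end{lemma}

\begin{proof}
Let $r=m$, and let $c\in D(N)$ have prime order. By \eqref{noiso}, $N\cong\Z_2^4$ acts on a sphere
$X\subset M^c$, preserving orientation. Some nontrivial element of $N$ is trivial on $X$, and its lifts act
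on $L|_X$ by scalars. So it lies in the radical of the pairing, a contradiction.

Let $r=2$, so that $n=3$. Choose an involution $a\in N$ whose orbit under $N_G(N)$ has odd size, and let
$b\in N-\langle a\rangle$. Then $b$ interchanges the two weights of $a$. So $M^a$ consists of two spheres $X$
and $bX$, and $D(N)$ preserves both. If $c\in D(N)$ of prime order were trivial on $X$, it would fix $X$ and
$bX$ with the same weight. Two disjoint spheres would then lie in a single sphere of $M^c$, which is
impossible. Thus $D(N)$ acts effectively on $X$.

The centralizer of $a$ in $N_G(N)$ is generated by $N$ and the stabilizer of $X$ in this centralizer. The
normalizer of $A_5$ in $O(3)$ induces only inner automorphisms. So if $D(N)\cong A_5$, a subgroup of odd index
in $N_G(N)$ maps trivially to $\Out(A_5)=\Z_2$. Hence all of $N_G(N)$ does.
\end{proof}

\begin{proposition}
If $N$ as above is normal in $G$, then $G$ is standard.
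\end{proposition}

\begin{proof}
Up to equivalence, $\wt N$ has a unique irreducible unitary representation in which $S^1$ acts by scalar
multiplication. It has degree $r$ and is faithful. By uniqueness, conjugation by a lift of $g\in G$ is
implemented by a unitary or antiunitary map, according to $\eps(g)$, and this map is unique up to a scalar.
We obtain a compatible homomorphism $\rho:G\to\Gamma_r$ with kernel $D=D(N)$. If $r=m$, Lemma 6 completes
the proof.

Let $r=2$. If $j$ is the quaternionic structure on $\C^2$, then $\Gamma_2=PU(2)\times\langle j\rangle$, and
\[
PU(2)\times\Gamma_2\cong PU(2)\times PU(2)\times\langle j\otimes j\rangle\leq\Gamma_4 .
\]
So $G$ is standard if $D=1$. If $D\cong A_5$, then $G=D\times C_G(D)$ by Lemma 6, and $\rho$ is injective on
the second factor. Again $G$ is standard.

Every other finite subgroup of $SO(3)$ has a characteristic subgroup $B$ which has prime order or is a
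four-group. In the first case $B$ is thin, and Proposition 3 applies. In the second case $B$ is not cyclic, so
it is twisted by the observation following \eqref{noiso}. Then $N\times B$ is a normal subgroup with
nondegenerate pairing and $r=4$. This case has been settled.
\end{proof}

\subsubsection{Scalar Subgroups}

\begin{proposition}
If $G$ has a scalar normal subgroup and no thin normal subgroup, then $G$ has a compatible embedding in
$\hU(3)$. Since $\hU(3)\leq\Gamma_4$, the group $G$ is standard.
\end{proposition}

\begin{proof}
The isolated fixed point of a scalar normal subgroup is fixed by $G$, so the action is pointed. Hence every
nontrivial abelian normal $p$-subgroup of $G$ contained in $G_0$ is untwisted, and therefore scalar. Let
$C=Z(G_0)$. By Lemma 3(a), $C$ is cyclic, $G$ acts on it through $\eps$, and it contains every abelian normal
subgroup of $G$ which lies in $G_0$.

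For a nontrivial Sylow $q$-subgroup $C_q$ of $C$, write $M^{C_q}=F_q\sqcup\{y_q\}$. Let $\psi_q$ be the ratio of
the weights on $F_q$ and at $y_q$. The product $\psi$ of the $\psi_q$ is a faithful character of $C$.

\underline{Step 1}: \emph{the primes $q\neq3$.} Let $Q$ be a Sylow $q$-subgroup of $G$, and assume $C_q\neq1$.
The mod $q$ Euler characteristic of $F_q$ is $3$, so $Q$ fixes a point $w\in F_q$ (cf. [2, Ch.~III]). From the
action on $\Hom(L_{y_q},L_w)$ we see that
\begin{equation}\label{ext}
\psi_q\text{ extends to a compatible homomorphism }Q\to\hU(1).
\end{equation}
In particular $C_q\cap(Q\cap G_0)'=1$. Since $C_q$ is central in $G_0$, transfer gives $C_q\cap G_0'=1$. Thus
$C\cap G_0'$ is a $3$-group. For every $q\neq3$ the center of $O_q(G_0)\cap G_0'$ lies in $C\cap G_0'$, so this
intersection is trivial. Hence $O_q(G_0)=C_q$.

\underline{Step 2}: \emph{there is a compatible homomorphism $\rho:G\to\Gamma_3$ with kernel $C$. On a subgroup of
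$G_0$ which contains $C$ and has index prime to $3$, it lifts to $U(3)$ with $C$ acting by $\psi$.}

Every characteristic abelian subgroup of $O_3(G_0)$ is cyclic. By P.~Hall's theorem [8, Theorem 5.4.9], either
$O_3(G_0)=C_3$, or $O_3(G_0)=C_3R$ with $R$ a characteristic extraspecial subgroup of exponent $3$.

Consider the second alternative, and let $B$ be a maximal elementary abelian subgroup of $R$. Then $R/B$ embeds in
$W(B)\leq S_3$, so $|R|=27$. Moreover $R$ permutes three components of $M^B$ cyclically and fixes a point. Hence
$M^B$ consists of four points. The group $C_{G_0}(R)$ fixes all four and has the same weight at the three which
$R$ permutes. By Lemma 4, the ratio of this weight to the fourth is a faithful character. So $C_{G_0}(R)$ is
cyclic, and it equals $C$.

The group $RC$ has a unique irreducible representation in which $C$ acts by $\psi$, and its degree is $3$. As in
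Proposition 4, this representation yields $\rho$. The quotient $G_0/RC$ embeds in $SL_2(3)$, so its Sylow
$3$-subgroup is cyclic. An invariant irreducible representation extends over a cyclic quotient, and this gives the
required lift.

Now consider the first alternative. The Fitting subgroup of $G_0$ is $C$. If $G_0$ has no component (that is, no
quasisimple subnormal subgroup), then $G_0=C$. In this case let $\rho$ send $G-G_0$ to complex conjugation.

Otherwise the center of each component lies in the $3$-group $C\cap G_0'$, so each component contains a
four-group. The $2$-rank of $G_0$ is at most $3$ by Lemma 3(c). Hence there is exactly one component $E$. The
generalized Fitting subgroup $CE$ contains its centralizer, so $C_{G_0}(E)=C$. Proposition 2(b) gives $\rho$ and
shows that $G_0=CE$. The restriction of $\rho$ to $E$ lifts to a linear representation of degree $3$. After
replacing $\rho$ by its complex conjugate if necessary, this representation agrees with $\psi$ on $Z(E)$. It then
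extends to $CE$.

\underline{Step 3}: \emph{lifting $\rho$.} Let $G/C$ act on $S^1$ through $\eps$, and consider two classes in
$H^2(G/C;S^1)$. The class $\alpha$ is obtained by pushing the extension $G$ forward along $\psi$. The class $\beta$
is obtained by pulling $\hU(3)\to\Gamma_3$ back along $\rho$. If $\alpha=\beta$, then $\rho$ lifts to a homomorphism
$G\to\hU(3)$ in which $C$ acts by $\psi$, and such a lift is injective.

It suffices to compare the two classes on Sylow subgroups (cf. [4, III.10]). They agree on a Sylow $3$-subgroup by
Step 2. Let $q\neq3$. The extension $\hU(1)\to\Z_2$ splits, so the determinant shows that $3\beta=0$. Hence $\beta$
vanishes on the Sylow subgroup $Q/C_q$. The restriction of $\alpha$ to $Q/C_q$ is the push-forward of the extension
$Q$ along $\psi_q$. It vanishes trivially if $C_q=1$, and by \eqref{ext} otherwise.
\end{proof}

\subsection{Arbitrary Finite Groups}

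\begin{proof}[Proof of Theorem 1]
If $G_0=1$, then $|G|\leq2$ and there is nothing to prove.

\underline{Case 1}: $G_0$ contains a nontrivial abelian normal subgroup of $G$. Choose a minimal one, $N$. It is
elementary abelian, and the radical of its pairing is normal in $G$. If the radical is trivial, Proposition 4
applies. Otherwise $N$ is thin or scalar, and Proposition 3 or Proposition 5 applies.

\underline{Case 2}: There is no such subgroup. The socle of $G_0$ is then a product of nonabelian simple groups, and
its centralizer in $G_0$ is trivial. If there is only one factor, the homomorphism $\pi$ is injective, and
Proposition 2 shows that $G$ is standard.

Suppose that there are several factors. Each contains a four-group. By Lemma 3(c), $n=3$ and there are exactly two
factors $E_1$ and $E_2$. Moreover, for four-groups $V_i<E_i$ the pairing on $V_1\times V_2$ is nondegenerate. Since
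$E_2$ is perfect, $\wt E_2$ centralizes $\wt E_1$. So the pairing is nondegenerate on $V_1$, and $E_2\leq D(V_1)$. By
Lemma 6, $E_2=D(V_1)\cong A_5$. In the same way $E_1=D(V_2)\cong A_5$.

Let $G_1$ be the subgroup of $G$ which normalizes both factors. The Frattini argument gives $G_1=E_1N_{G_1}(V_1)$. So
$G_1$ induces only inner automorphisms on $E_2$ by Lemma 6, and likewise on $E_1$. It follows that the image of $G$ in
$\Aut(E_1\times E_2)=S_5\wr\Z_2$ is conjugate into $A_5\wr\Z_2$. Together with $\eps$, this embeds $G$ in
\[
(A_5\wr\Z_2)\times\{\pm1\}\ \leq\ PO(4)\times\{\pm1\}\ \leq\ \Gamma_4 ,
\]
where $-1$ acts by complex conjugation. Thus $G$ is standard.
\end{proof}

\section{Remarks}

\noindent\textbf{Remark 3.1}: \emph{Only the primes dividing $|G|$ matter. Let $G\neq1$ act effectively on a closed
connected oriented $2n$-manifold $M$, where $n=2$ or $3$. Suppose that for every prime $p$ dividing $|G|$, the ring
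$H^*(M;\Z_{(p)})$ is that of $\CP^n$. Then $G$ embeds in $\Gamma_{n+1}$.}

Indeed, $H^1(M;\Z)=0$, and the torsion subgroup of $H^2(M;\Z)$ has order $t$ prime to $|G|$. Let $x$ be $t$ times a
generator of $H^2(M;\Z)$ modulo torsion. Then $g^*x=\pm x$ for all $g\in G$, and the circle bundle of $x$ is a mod $p$
homology sphere for each $p$ dividing $|G|$. The proof above uses no other homological information.

\medskip
\noindent\textbf{Remark 3.2}: Isomorphism cannot be replaced by conjugacy in Theorem 1. Hambleton and Lee observed that
$\Z_p\times\Z_p$ has locally linear actions on $\CP^2$ which are not conjugate to linear ones (cf. [7]).

\medskip
\noindent\textbf{Remark 3.3}: We do not decide the Problem for $n\geq4$. In that range a normal subgroup can have
multiplicities $(3,2)$, for example. Its fixed set then has a $4$-dimensional component and no isolated point, and
neither Proposition 3 nor Proposition 5 applies.

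\section*{References}
\begin{flushleft}
[1] A. Borel et al., Seminar on Transformation Groups, Ann. of Math. Studies 46, Princeton Univ. Press, 1960.

[2] G. E. Bredon, Introduction to Compact Transformation Groups, Academic Press, New York, 1972.

[3] G. E. Bredon, Sheaf Theory, 2nd ed., Grad. Texts in Math. 170, Springer, New York, 1997.

[4] K. S. Brown, Cohomology of Groups, Grad. Texts in Math. 87, Springer, New York, 1982.

[5] W. Chen, S. Kwasik and R. Schultz, Finite symmetries of $S^4$, arXiv:1412.5901.

[6] J. H. Conway, R. T. Curtis, S. P. Norton, R. A. Parker and R. A. Wilson, Atlas of Finite Groups, Oxford Univ. Press, 1985.

[7] A. L. Edmonds, A survey of group actions on 4-manifolds, arXiv:0907.0454.

[8] D. Gorenstein, Finite Groups, 2nd ed., Chelsea, New York, 1980.

[9] D. Gorenstein, R. Lyons and R. Solomon, The Classification of the Finite Simple Groups, Number 3, Math. Surveys Monogr. 40, Amer. Math. Soc., 1998.

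[10] I. Hambleton and R. Lee, Finite group actions on $P^2(\C)$, J. Algebra 116 (1988), 227--242.

[11] A. Hattori and T. Yoshida, Lifting compact group actions in fiber bundles, Japan. J. Math. 2 (1976), 13--25.

[12] B. Kolev, Sous-groupes compacts d'hom\'eomorphismes de la sph\`ere, Enseign. Math. 52 (2006), 193--214.

[13] S. Kwasik and F. Sun, Topological symmetries of $\R^3$, arXiv preprint, 2016.

[14] M. P. McCooey, Symmetry groups of four-manifolds, Topology 41 (2002), 835--851.

[15] I. Mundet i Riera, Actions of large finite groups on manifolds, arXiv:2303.07784.

[16] J. C. Su, Transformation groups on cohomology projective spaces, Trans. Amer. Math. Soc. 106 (1963), 305--318.

[17] D. M. Wilczy\'nski, Group actions on the complex projective plane, Trans. Amer. Math. Soc. 303 (1987), 707--731.

[18] D. M. Wilczy\'nski, Symmetries of homology complex projective planes, Math. Z. 203 (1990), 309--319.

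[19] S. Ye, Topological symmetries of simply-connected four-manifolds and actions of automorphism groups of free groups, arXiv:1802.01757.
\end{flushleft}

\end{document}
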